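# Monodromy groups of exponential sums: independence of $p$ and of $\ell$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Katz's problem of comparing the geometric monodromy group of a family of exponential sums in large characteristic with the differential Galois group of the corresponding family of exponential integrals. The family is arbitrary, the groups need not be reductive, and the excluded primes do not depend on the characters in the sum. We also prove that the identity components of the convolution monodromy groups of Katz and Forey–Fresán–Kowalski are independent of $\ell$. The second proof uses Drinfeld's idea of comparing monodromy groups through their Grothendieck semirings.

## 1. Results

### 1.1. Katz's comparison problem

Let $h:Y\to X$ be a separated morphism of schemes of finite type over $\mathbf Z$. Let $f$ be a function on $Y$ and $g:Y\to\mathbf G_m^e$ a morphism. For a finite field $k$ of characteristic $p$, a nontrivial additive character $\psi$, and a character $\chi$ of $(k^\times)^e$, consider the sums
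$$\sum_{y\in Y(k),\ h(y)=x}\psi(f(y))\,\chi(g(y)),\qquad x\in X(k).$$
Their distribution is controlled by the monodromy groups of the sheaves
$$R^ih_!\big(\mathcal L_\psi(f)\otimes\mathcal L_\chi(g)\big).\tag{1}$$
These sheaves are usually wildly ramified, and the specialization theory of fundamental groups does not relate different $p$. Katz [K1, K2] proposed that for large $p$ their monodromy is governed by the differential equation of the integrals $\int e^fg^\alpha\,\omega$.

**Previous results.** Katz proved such a comparison for Fourier transforms on the affine line with reductive differential Galois group [K2, Ch. 14]. In that case there is one parameter $x$, and it enters only through a phase $xf(y)$. Special families, such as hypergeometric ones, have been treated by computing both groups [K2]; see [XY] for recent work on rigid connections. Equidistribution theorems as $p\to\infty$, such as [SFFK, Thm. 7.22], take the monodromy groups as an input. I know of no earlier theorem giving independence of $p$ for a general family, even for the identity component.

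**Setting.** Let $R\subset\mathbf C$ be a finitely generated ring. Let $X$ be a smooth separated $R$-scheme of finite type with geometrically connected fibres of dimension $d$. Let $\pi:\mathbf A^1_X\to X$ be the projection and $z$ the coordinate on $\mathbf A^1$.

A *base* consists of:

- a scheme $S=\operatorname{Spec}R'$, where $R'\subset\mathbf C$ is étale over $R$;
- a prime $\ell$ invertible on $S$;
- an isomorphism $\overline{\mathbf Q}_\ell\simeq\mathbf C$, which we use as an identification.

For $K\in D^b_c(\mathbf A^1_{X_S},\overline{\mathbf Q}_\ell)$, a point $s\in S(k)$ with $k$ finite, and a nontrivial additive character $\psi$ of $k$, put
$$\Phi_{s,\psi}(K)=R\pi_!\big(K_s\otimes\mathcal L_\psi(z)\big),\qquad \Phi_{\rm dR}(K)=\pi_!\big(K_{\rm dR}\otimes e^z\big).$$
Here $K_{\rm dR}$ is the regular holonomic complex corresponding to $K_{\mathbf C}$. Operations and degrees for $D$-modules are normalized to match those for sheaves under Riemann–Hilbert, so connections sit in degree $0$. A complex is *adapted* to a stratification if it is lisse on each stratum.

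For a linear algebraic group $G$, let $G^+$ be the common kernel of the characters of $G^\circ$. If $G$ is reductive, $G^+$ is the derived group of $G^\circ$.

**Theorem A.** *Fix a stratification $\Sigma$ of $\mathbf A^1_X$ and an integer $n$. After inverting one nonzero element of $R$, there is an open $U\subset X$, surjective over $R$, such that the following holds for every base, every $K$ adapted to $\Sigma$, every $i$, and every $(s,\psi)$.*

*The sheaf $\mathcal F=\mathcal H^i\Phi_{s,\psi}(K)$ is lisse on $U_s$, of rank equal to the generic rank of $M=\mathcal H^i\Phi_{\rm dR}(K)$. Suppose this rank is at most $n$. Let $H$ be the geometric monodromy group of $\mathcal F$, and $G$ the differential Galois group of $M$ over $\mathbf C(X)$. Then, after a suitable identification of the underlying vector spaces,*
$$H\subset G,\qquad H^\circ=G^+,\qquad H\cdot G^\circ=G.\tag{2}$$
*In particular $H=G$ if $G^\circ$ has no nontrivial character, for instance if $G^\circ$ is semisimple.*

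Equality cannot hold in general: $e^x$ has group $\mathbf G_m$, while $\mathcal L_\psi(x)$ has group $\mu_p$.

**Corollary.** *Let $(h,f,g)$ be as above, with $X$ as in the setting and $R=\mathbf Z$. There is $p_0$ such that (2) holds for the sheaves (1), for all $p>p_0$, all $k,\psi,\chi,i$, and all $\ell\ne p$. Here $M$ is the $i$-th Gauss–Manin connection with compact supports of $e^fg^\alpha$, where $\alpha\in(\mathbf Q/\mathbf Z)^e$ corresponds to $\chi$. In particular, the geometric monodromy is finite if and only if $G^\circ$ is a torus.*

To define $\alpha$, let $N$ be the order of $\chi$ and choose a homomorphism $\mathbf Z[\zeta_N,1/N\ell]\to k$. Then $\mathcal L_\chi$ is the reduction of a Kummer sheaf $\mathcal L_\alpha$ over this ring, and $\alpha$ is the exponent of its complex fibre.

### 1.2. Sums indexed by characters

Let $\mathbb G$ be a connected commutative algebraic group over a finite field. Katz [K5] for $\mathbf G_m$, and Forey–Fresán–Kowalski [FFK] in general, attach to a perverse sheaf on $\mathbb G$ groups $G^{\rm geo}\subset G^{\rm ari}\subset GL(V)$. These control the distribution of the discrete Fourier transforms of its trace functions.

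In [FFK] it is asked to what extent these groups are independent of $\ell$. The general result there is that $\dim V$, the rank of $G^{\rm ari}$, and its number of components are independent of $\ell$.

**Theorem B.** *For $j=1,2$, fix $\ell_j\neq p$ and $\overline{\mathbf Q}_{\ell_j}\simeq\mathbf C$. Let $M_j$ be an arithmetically semisimple $\ell_j$-adic perverse sheaf on $\mathbb G$, pure of weight $0$. Suppose $M_1$ and $M_2$ have the same trace functions over all finite extensions. Then there is an isomorphism $V_1\simeq V_2$ carrying $(G_1^{\rm ari})^\circ$ onto $(G_2^{\rm ari})^\circ$ and $(G_1^{\rm geo})^\circ$ onto $(G_2^{\rm geo})^\circ$.*

This is the analogue for convolution groups of the theorems of Chin [Ch] and D'Addezio [DA] on lisse sheaves. We do not claim that the full disconnected groups are isomorphic.

### 1.3. Method

Drinfeld [Dr2] compares monodromy groups for different $\ell$ in two steps. He identifies their Grothendieck semirings on all finite covers. He then reconstructs the groups from the semirings, extending [KLV]. We follow this plan for Theorem B, and one step in the proof of Theorem A resembles it, but each problem needs a different reconstruction statement.

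For Theorem A the semirings agree only in bounded degree, since $\mathcal L_\psi^{\otimes p}$ is trivial. Proposition 2.1 shows that for nested groups a bounded part of the semiring determines $G^+$. We obtain the nesting from a relative version of Katz's convolution category [K2, Ch. 12], which also underlies exponential motives [FJ]. The component group is then read off from objects that become trivial on a finite cover.

For Theorem B the whole semirings agree, but finite covers are not available. Proposition 2.2 reconstructs the identity component without them.

## 2. Reconstruction

Groups in this section are linear algebraic groups over $\mathbf C$, possibly disconnected.

Let $P_a$ be the space of functions on $GL(V)$ given by polynomials of degree at most $a$ in the entries of $g$ and $g^{-1}$. The group $GL(V)$ acts on it by right translation.

**Proposition 2.1.** *For each $n$ there is $a=a(n)$ with the following property. If $H\subset G\subset GL(V)$, $\dim V\le n$, and every $H$-stable subspace of $P_a$ is $G$-stable, then $H\supset G^+$.*

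For reductive groups, the hypothesis says that the irreducible representations of $G$ occurring in tensors of degree at most $a$ stay irreducible and distinct on $H$. In other words, the Grothendieck semirings agree up to degree $a$.

*Proof.* By Jordan's theorem there is $J$ such that every finite subgroup of $GL_{n^2}(\mathbf C)$ has an abelian subgroup of index at most $J$. Take $a=\max(2n,2J)$.

The functions in $P_a$ vanishing on $H$ form an $H$-stable subspace. It is therefore $G$-stable, and evaluating translates at $1$ gives:

$(*)$ An element of $P_a$ that vanishes on $H$ vanishes on $G$.

We use only $(*)$ from now on. It implies that $H$ and $G$ have the same stable subspaces in every representation with matrix coefficients in $P_a$.

*Suppose first that $G$ is reductive.* Then $H$ acts semisimply on $V$, so $H$ is reductive. Its Lie algebra $\mathfrak h\subset\operatorname{End}V$ is $G$-stable. Write $[\mathfrak g,\mathfrak g]=([\mathfrak g,\mathfrak g]\cap\mathfrak h)\oplus\mathfrak s$ with $\mathfrak s$ a $G$-stable semisimple ideal. Since $[\mathfrak h,\mathfrak s]\subset\mathfrak h\cap\mathfrak s=0$, the group $H$ acts on $\mathfrak s$ through a finite quotient.

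If $\mathfrak s\ne0$, Jordan's theorem gives a line $L\subset\mathfrak s$ whose $H$-orbit has at most $J$ elements. The $J$-th powers of these lines span an $H$-stable, hence $G$-stable, subspace of $\operatorname{Sym}^J\operatorname{End}V$ of dimension at most $J$. The $J$-th powers of $J+1$ distinct lines are linearly independent. So the $G$-orbit of $L$ is finite, and $L$ is a one-dimensional ideal of $\mathfrak s$. This is impossible. Thus $\mathfrak s=0$ and $H\supset G^+$.

*In general*, write $G=G_u\rtimes G_r$ with $G_u$ unipotent and $G_r$ reductive. Choose a $G$-stable filtration of $V$ with semisimple quotients and split it $G_r$-equivariantly. The projection $\gamma:G\to G_r$ takes a matrix to its block-diagonal part. Hence $(*)$ also holds for $\gamma(H)\subset G_r$. By the first case, $\gamma(H)$ is reductive and contains $G_r^+$.

It follows that $H_u=H\cap G_u$. By Mostow's theorem we may choose $G_r$ to contain a Levi subgroup of $H$, and then $H=H_u\rtimes\gamma(H)$. The condition
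$$\log\big(g\,\gamma(g^{-1})\big)\in\operatorname{Lie}H_u$$
holds on $H$. On $G$ it is given by polynomials of degree at most $2n$, so by $(*)$ it holds on all of $G$. Taking $g\in G_u$ gives $G_u=H_u$. Therefore $H\supset G_u\rtimes G_r^+=G^+$. ∎

Write $K^+(G)$ for the Grothendieck semiring of representations of $G$. The use of the Weyl integration formula in the next proof follows Larsen–Pink [LP].

**Proposition 2.2.** *Let $G,G'$ be reductive. Let $\varphi:K^+(G)\to K^+(G')$ be a semiring isomorphism commuting with exterior powers. Then there is an isomorphism $G^\circ\simeq G'^\circ$ under which $W|_{G^\circ}\simeq\varphi(W)|_{G'^\circ}$ for every representation $W$ of $G$.*

*Proof.* The map $\varphi$ preserves irreducibility, the multiplicity of the trivial representation, and dimension (by exterior powers). It induces an isomorphism of the algebras of regular class functions, compatible with evaluation at $1$.

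Let $T$ be a maximal torus of $G$, and let $\Omega$ be the image of $N_G(T)$ in $\operatorname{Aut}T$. The component of $G/\!/G$ containing $1$ is $T/\Omega$. We therefore get an isomorphism $\theta:T/\Omega\to T'/\Omega'$.

Choose $W$ such that both $W$ and $\varphi(W)$ are faithful, and diagonalize $T$ and $T'$ in these representations. If $\theta[t]=[t']$, then $t$ and $t'$ have the same characteristic polynomial, so $t'=\sigma t$ for a permutation $\sigma$ of the coordinates. Thus $T$ is the union of the finitely many closed sets
$$\{t:\ \sigma t\in T',\ \theta[t]=[\sigma t]\}.$$
One of them equals $T$. Since $\dim T=\dim T'$, the corresponding $\sigma$ is an isomorphism $T\simeq T'$. Identify the tori by it. Then every $W$ has the same weights as $\varphi(W)$. Also $\Omega$ and $\Omega'$ have the same orbits on $T$, so $\Omega=\Omega'$.

Put $\Delta=\prod_\alpha(1-\alpha)$, the product over all roots of $G^\circ$, and define $\Delta'$ similarly. Both are $\Omega$-invariant. Extend a regular function $F$ on $T/\Omega$ by zero to $G/\!/G$. By Weyl's formula, the multiplicity of the trivial character in $F$ is $c\int F\Delta$. The integral is over the compact torus, and $c>0$ is independent of $F$. Hence $c\Delta=c'\Delta'$.

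The divisor of $\Delta$ determines the roots. Indeed, for a primitive character $\beta$, the roots proportional to $\beta$ are either absent or equal to $\pm r\beta$ for a single $r\geq 1$. In the latter case exactly $r$ translates of $\ker\beta$ occur in the divisor, and in the former none do. So the two groups have the same roots.

Their root reflections lie in $\Omega$, so they are orthogonal for one $\Omega$-invariant inner product. Hence the coroots agree too. The isomorphism theorem extends $T=T'$ to $G^\circ\simeq G'^\circ$. Finally, a representation of $G^\circ$ is determined by its weights. ∎

We also need the following form of the observability criterion of [BHM].

**Lemma 2.3.** *Let $A,B$ be subgroups of $\mathcal G$, and let $L$ be an $A$-stable line in a representation $W$ of $\mathcal G$. Suppose that for each simple subquotient $W'$ of $W$, the group $A$ acts semisimply on $W'$ and $(W\otimes W'^\vee)^A\subset(W\otimes W'^\vee)^B$. Then $L$ is $B$-stable.*

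*Proof.* The character of $A$ on $L$ occurs in some $W'$. By semisimplicity its inverse occurs on a line $L'\subset W'^\vee$. The line $L\otimes L'$ is fixed pointwise by $A$, hence by $B$. So $B$ stabilizes $L$. ∎

## 3. Results used from sheaf theory

To *shrink* $R$ is to invert a nonzero element. We may assume that $R$ is smooth over $\mathbf Z$. "ULA" means universally locally acyclic.

**(T) Tameness** ([SGA1, XIII], [K3, §4.7]). Let $Z$ be smooth over $\mathbf Z[1/\ell]$. Let $\bar Y\to Z$ be smooth, and let $j:Y\to\bar Y$ be the complement of a relative normal crossings divisor $E$. Let $L$ be lisse on $Y$.

- The sheaf $L$ is tame along $E$ on every fibre, and $j_!L$ is ULA over $Z$.
- If $E$ is smooth over $Z$, then $j_*L$ is ULA and commutes with base change.
- If $\bar Y\to Z$ is proper, we call $\bar Y$ a *good compactification*. Then $R(Y\to Z)_!L$ is lisse, and the monodromy groups of $L$ on the components of geometric fibres are unchanged under specialization.

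**(U) Uniformity** (compare [KL, §3]). Let $u:Y\to Z$ be a separated morphism of $R$-schemes of finite type, with $Y$ stratified. After shrinking $R$, there is a stratification of $Z$ such that, over every base, $Ru_!$ takes adapted complexes to adapted complexes.

Here is why one choice works for all bases. Over a generic point of $Z$ of characteristic $0$, refine the strata of $Y$ to be smooth and give them good compactifications. Spread these out and apply (T). Continue by noetherian induction on $Z$, shrinking $R$ to remove pieces that do not dominate it. No choice depends on the sheaf or the base.

**(HS) Relative perversity** ([HS, Thms. 1.9 and 1.10]). Let $T$ be a connected regular scheme on which $\ell$ is invertible. The ULA complexes on a separated $T$-scheme of finite type carry a $t$-structure whose heart consists of the fibrewise perverse ones. Restriction of this heart to the generic fibre is exact and fully faithful, with image stable under subquotients. If $T$ is smooth of dimension $d$ over a field, objects of the heart become perverse after the shift $[d]$.

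In particular, on an open subset of $\mathbf A^1_T$, an object of the heart is lisse if its generic fibre extends to a lisse complex. By normality, subquotients of lisse objects are lisse.

**(P) The affine line** ([L2], [K2, Chs. 2 and 7]). Work over an algebraically closed field. In characteristic $p$, let $P$ be a perverse sheaf on $\mathbf A^1$, tame at $\infty$, and put $\mathcal L=\mathcal L_\psi(z)$. Over $\mathbf C$, let $P$ be a regular holonomic module, and put $\mathcal L=e^z$. Then
$$R\Gamma_c(P\otimes\mathcal L)\simeq R\Gamma(P\otimes\mathcal L).$$
This complex is concentrated in degree $0$ and has dimension $\operatorname{rk}P+\chi_c(P)$, where $\operatorname{rk}$ is the generic rank. These statements follow from Artin vanishing and the Euler characteristic formula, since all slopes of $P\otimes\mathcal L$ at $\infty$ equal $1$.

**(S) Semisimplicity.** Projective direct image preserves semisimplicity of algebraic holonomic $D$-modules [M, Ch. 19]. It also preserves geometric semisimplicity of perverse sheaves defined over a finite field ([BBD, §§5.3–5.4], using purity from [Laf, Ch. VII] and [D2]). In both cases we mean that the image is a sum of shifts of semisimple objects.

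## 4. A common Tannakian category

Shrink $R$ and choose a dense open $U\subset X$ and a closed $D\subset\mathbf A^1_U$ with these properties:

- $U$ is surjective over $R$ and has a good compactification;
- $D$ is finite étale over $U$ and contains the zero section;
- complexes adapted to $\Sigma$ are lisse on $D$ and on its complement.

Fix a base and put $T=U_S$. Let $\mathscr D$ be the category of complexes on $\mathbf A^1_T$ that are ULA over $T$ and lisse off some closed subset finite over $T$. By (T), it contains every $K$ adapted to $\Sigma$. Let $\mathscr P$ be its heart for the $t$-structure of (HS).

By (T), objects of $\mathscr D$ are tame at $\infty$ on every fibre, and their extensions by zero to $\mathbf P^1_T$ are ULA. So $R\pi_!K$ is lisse for $K\in\mathscr D$. Let $\mathscr D_0$ be the subcategory defined by $R\pi_!K=0$.

A perverse sheaf on $\mathbf A^1$ has compactly supported cohomology only in degrees $0$ and $1$. So, for a complex $C$ on a geometric affine line,
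$$R\Gamma_c(C)=0\ \Longrightarrow\ R\Gamma_c({}^p\mathcal H^jC)=0\ \text{ for all }j.\tag{3}$$
Hence $\mathscr D_0$ is stable under truncation. Its heart $\mathscr E$ is an abelian category. A nonzero object of $\mathscr E$ has positive rank, since a nonzero punctual sheaf has nonzero cohomology.

Let $K*K'=R\,\mathrm{sum}_!(K\boxtimes_TK')$ be additive convolution over $T$. The next lemma needs no shrinking of $T$, even when sums of singular points collide.

**Lemma 4.1.** *Let $K,K'\in\mathscr D$ be lisse off $E,E'$, both finite over $T$. Then $K*K'$ lies in $\mathscr D$ and is lisse off $E+E'$.*

*Proof.* Extend $K(x)\otimes K'(w-x)$ by zero to $\mathbf P^1_x\times\mathbf A^1_w\times T$. The convolution is its direct image to $Z=\mathbf A^1_w\times T$.

The sets $\{x\in E\}$ and $\{w-x\in E'\}$ are finite over $Z$, so they are closed and miss $x=\infty$. Near $x=\infty$ the complex is thus ULA over $Z$ by (T), hence also over $T$. Elsewhere it is an external product of complexes ULA over $T$. By properness, $K*K'$ is ULA over $T$.

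Over the complement of $E+E'$ the two sets are disjoint. Near each finite point one factor is then lisse and the other is ULA over $Z$. So the direct image is lisse there. ∎

**Proposition 4.2.** *The category $(\mathscr E,*)$ is neutral Tannakian, and the dimension of an object is its rank. Moreover:*

1. *Each $\Phi_{s,\psi}$ is an exact tensor functor from $\mathscr E$ to lisse sheaves on $U_s$. The generic fibre of $\Phi_{\rm dR}$ is an exact tensor functor to differential modules over $\mathbf C(X)$.*
2. *There is an exact functor $\mathscr P\to\mathscr E$, $P\mapsto\mathbf 1*P$. It is the identity on $\mathscr E$ and does not change any $\Phi$.*
3. *If $W\in\mathscr E$ is lisse off $E$, with $E$ finite over $T$, its dual is lisse off $-E$.*

*Proof.* Let $K\in\mathscr D$. The cohomology sheaves of $K_s\otimes\mathcal L_\psi$ have constant Swan conductor at $\infty$. So the extension by zero of this complex is ULA over $U_s$ by [L1, Thm. 2.1.1], and $\Phi_{s,\psi}(K)$ is lisse.

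By (P) and base change, each $\Phi$ sends $\mathscr P$ to objects whose fibres all lie in degree $0$. For $W\in\mathscr E$ these fibres have dimension $\operatorname{rk}W$. The Künneth formula and $\mathrm{sum}^*\mathcal L=\mathcal L\boxtimes\mathcal L$ make each $\Phi$ symmetric monoidal.

Let $\omega$ be a geometric stalk of one $\Phi_{s,\psi}$. It is $t$-exact and kills no nonzero object of $\mathscr E$. So an object of $\mathscr D_0$ lies in $\mathscr E$ exactly when its image under $\omega$ lies in degree $0$. By Künneth, $\mathscr D_0$ is an ideal for convolution. Therefore $\mathscr E*\mathscr P\subset\mathscr E$.

Let $j:\mathbf G_m\to\mathbf A^1$ and put $\mathbf 1=Rj_*\overline{\mathbf Q}_\ell(1)[1]\in\mathscr E$. There is a triangle
$$\overline{\mathbf Q}_\ell(1)[1]\to\mathbf 1\to\delta_0.$$
We have $K*\overline{\mathbf Q}_\ell=\pi^*R\pi_!K$ and $\Phi(\overline{\mathbf Q}_\ell)=0$. Thus $\mathbf 1$ is a unit for $\mathscr E$, and statements 1 and 2 follow.

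Put $W^\vee=\mathbf 1*[-1]^*\mathbb DW$, where $\mathbb D$ is duality relative to $T$. The restriction of $W*[-1]^*\mathbb DW$ to $z=0$ is $R\pi_!(W\otimes\mathbb DW)$. The trace map therefore gives a morphism $W*W^\vee\to\mathbf 1$. Under $\omega$ this becomes the cup product pairing, which is perfect by (P) and Poincaré duality. In particular, objects of rank one are invertible. By [DM, Prop. 1.20], $\mathscr E$ is Tannakian, and the pairing identifies $W^\vee$ with the dual of $W$. Statement 3 follows from Lemma 4.1. ∎

## 5. Comparing invariants

Let $q:\mathbf A^1_T\to\mathbf A^1_S$ be the projection. For $W\in\mathscr E$, let $c(W)$ be the generic rank of $\mathcal H^{2d-1}(Rq_!W)$. Call $W$ *good* if $Rq_!W$ is lisse off a closed subset finite over $S$.

Call $W$ *constant* if its two pullbacks to $T\times_ST$ are isomorphic. Restricting such an isomorphism to a slice shows that every $\Phi(W)$ is then geometrically trivial.

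**Lemma 5.1.** *Let $W\in\mathscr E$.*

1. *The coinvariants of the differential Galois group on $\Phi_{\rm dR}(W)$ have dimension $c(W)$.*
2. *If $W$ is good, the geometric coinvariants of every $\Phi_{s,\psi}(W)$ have dimension $c(W)$.*
3. *$W$ has a constant quotient in $\mathscr E$ of rank $c(W)$.*

*Proof.* Put $B=Rq_!W$. Let $t$ be either the given complex point of $S$ or a geometric point over $s$. All fibres of $\Phi(W)$ lie in degree $0$, so its top compactly supported cohomology is unchanged by passing to a dense open subset. The coinvariants are therefore, up to a Tate twist,
$$H^{2d}_c(U_t,\Phi(W))=H^{2d}_c(\mathbf A^1_t,B_t\otimes\mathcal L).$$

Put $Q_t={}^p\mathcal H^{2d}(B_t)$. In case 1, $B_t$ is regular and $\operatorname{rk}Q_t=c(W)$. In case 2, goodness and (T) show that $B_t$ is tame at $\infty$ and that $\operatorname{rk}Q_t=c(W)$.

Since $R\pi_!W=0$, we have $R\Gamma_c(B_t)=0$. Hence $R\Gamma_c(Q_t)=0$ by (3). By (P), the displayed group is $H^0_c(Q_t\otimes\mathcal L)$ and has dimension $c(W)$. This proves 1 and 2.

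For 3, let $\eta$ be the generic point of $S$ and put $Q={}^p\mathcal H^{2d}(B_\eta)$. The map $q$ is smooth with geometrically connected fibres. So the adjunction map $W_\eta[d]\to q^*Q(d)[d]$ is an epimorphism of perverse sheaves [BBD, 4.2.6]. Restrict it to the generic point of $T$, and extend it by (HS) to a quotient $W\to W^c$ in $\mathscr P$.

The complex $R\pi_!W^c$ is lisse and generically zero, so $W^c\in\mathscr E$. Its two pullbacks to $T\times_ST$ are generically isomorphic, hence isomorphic by (HS). Its rank is $\operatorname{rk}Q=c(W)$. ∎

In the next two lemmas, $E\subset\mathbf A^1_U$ is a closed subset finite over $U$. The shrinking of $R$ depends only on $E$, and the conclusions hold over every base.

**Lemma 5.2.** *After shrinking $R$, every object of $\mathscr E$ that is lisse off $E$ is good.*

*Proof.* After shrinking $R$, stratify $U$ by schemes $Z$, smooth over $\mathbf Z$, such that $(E_Z)_{\rm red}\to Z$ is finite étale. Let $W$ be lisse off $E$. Over $Z_S$, the extension by zero of its restriction to the complement of $E$ is ULA by (T). Hence its restriction to $E$ is ULA over $Z_S$, and so is lisse.

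Thus $W$ is adapted to a stratification depending only on $E$. By (U), $Rq_!W$ is adapted to a fixed stratification of $\mathbf A^1_R$. After shrinking $R$ again, the complement of the open stratum is finite over $R$. ∎

**Lemma 5.3.** *If $W\in\mathscr E$ is simple, the differential module $\Phi_{\rm dR}(W)$ is semisimple. After shrinking $R$, every $\Phi_{s,\psi}(W)$ is geometrically semisimple for every simple $W$ that is lisse off $E$.*

*Proof.* Apply Proposition 4.2(2) to a composition series of $W$ in $\mathscr P$. This gives $W\simeq\mathbf 1*P$ for a simple constituent $P$, so $\Phi(W)=\Phi(P)$.

Suppose $W$, and hence $P$, is lisse off $E$. Choose a dense open $U'\subset U$ over which $E_{\rm red}$ is finite étale. Shrink $R$ so that $U'$ is surjective over $R$, and so that $E_{\rm red}$ and its complement over $U'$ have good compactifications over $R$. Denote their inclusions by $i$ and $j$.

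By (HS) and (T), over $U'_S$ the object $P$ is $i_*L$ or $j_*L[1]$, with $L$ lisse and irreducible. By Clifford's theorem, $L$ is semisimple on the geometric generic fibre over $S$. By (T), it is semisimple on every geometric fibre. So $P_t[d]$ is a semisimple perverse sheaf on $\mathbf A^1\times U'_t$ for every geometric point $t$ of $S$. For the complex point this holds for every simple $W$, on a dense open subset depending on $W$, with no shrinking of $R$.

The twist $P_t[d]\otimes\mathcal L$ is also semisimple. Its slopes at $\infty$ all equal $1$. So, over a dense open subset of $U'_t$, its extension by zero to $\mathbf P^1$ is its intermediate extension, and is semisimple. Now apply (S). ∎

## 6. Proof of Theorem A

Let $a=a(n)$ be as in Proposition 2.1. Put $b=(2n+1)^{2a}$, which bounds $\dim P_a$, and put $m=2ab$. Let $E$ be the sum of $m$ copies of $D\cup(-D)$. Shrink $R$ as in Lemmas 5.2 and 5.3 for this $E$. All choices so far depend only on $\Sigma$ and $n$.

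Now fix a base, $K$, $i$ and $(s,\psi)$. Put
$$W_0=\mathbf 1*{}^p\mathcal H^i(K)\in\mathscr E,$$
using relative perverse cohomology. This object is lisse off $D$, and its realizations are $\mathcal F$ and $M$. So $\mathcal F$ is lisse and the ranks agree.

Assume the rank is at most $n$. Let $\mathcal G\subset GL(V)$ be the group of the Tannakian subcategory generated by $W_0$. Any two fibre functors of this category over $\mathbf C$ are isomorphic. So Proposition 4.2(1) realizes both $G$ and $H$ as subgroups of $\mathcal G$.

**Step 1: $G$ is normal in $\mathcal G$, and $H\subset G$.**

Let $N$ be the common kernel of the constant representations of $\mathcal G$. It is normal and contains $G$ and $H$. By parts 1 and 3 of Lemma 5.1, $G$ and $N$ have the same coinvariants in every representation of $\mathcal G$. By duality they have the same invariants.

By Chevalley's theorem, $G$ is the stabilizer of a line in some representation of $\mathcal G$. By Lemmas 5.3 and 2.3, $N$ stabilizes this line. Hence $G=N\supset H$.

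**Step 2: $H^\circ=G^+$.**

Say that a representation of $\mathcal G$ has degree at most $r$ if it is a subquotient of a sum of copies of $(\mathbf 1\oplus V\oplus V^\vee)^{\otimes r}$. By Lemma 4.1, Proposition 4.2(3) and (HS), objects of degree at most $m$ are lisse off $E$. By Lemmas 5.1 and 5.2, together with $H\subset G$, the groups $H$ and $G$ have the same invariants in them. By Lemma 5.3, $H$ acts semisimply on the simple ones.

Let $A\subset P_a$ be an $H$-stable subspace, of dimension $r\le b$. Apply Lemma 2.3 to the line $\bigwedge^rA$ in $W=\bigwedge^rP_a$. This is legitimate, since $W$ has degree at most $ab$ and each $W\otimes W'^\vee$ has degree at most $m$. We find that $A$ is $G$-stable. Proposition 2.1 now gives $H\supset G^+$.

Conversely, the radical of $H^\circ$ is unipotent by Grothendieck's theorem [D1, 1.3.8]. So $H^\circ$ has no nontrivial character, and $H^\circ\subset G^+$.

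**Step 3: every representation $W$ of $\mathcal G/G^\circ$ is good.**

The differential Galois group of $\Phi_{\rm dR}(W)$ is finite. So this connection becomes trivial on some nonempty connected étale $T_1\to T_{\mathbf C}$. Run the proof of Lemma 5.1 over $\mathbf C$ with $T_1$ in place of $T$. It shows that, over the generic point of $T_1$, the object $W$ has a quotient of full rank pulled back from $\mathbf A^1_{\mathbf C}$. The kernel has rank $0$ and no compactly supported cohomology, so it vanishes. Thus the singular points of $W$ over the generic point of $T$ are complex constants.

Let $F$ be the function field of $T$. Let $\delta\in F[z]$ be the monic separable polynomial with these points as roots. Its coefficients lie in $F\cap\mathbf C=\operatorname{Frac}R'$, the intersection being taken in $\mathbf C(X)$. They are also regular on $T$, because $T$ is normal and $W$ is lisse off a subset finite over $T$. Since $T\to S$ is faithfully flat, $\delta\in R'[z]$.

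Consider the regular scheme $T\times_S\{\delta\ne0\}$. The non-lisse locus of $W$ in it misses the generic fibre over $T$ and lies in a subset finite over $T$. So this locus has codimension at least $2$. By Zariski–Nagata purity and (HS), it is empty. Since $U$ has a good compactification, (T) shows that $Rq_!W$ is lisse on $\{\delta\neq0\}$. So $W$ is good.

**Step 4: $HG^\circ=G$.**

By Step 3 and Lemma 5.1, the finite subgroups $HG^\circ/G^\circ\subset G/G^\circ$ have the same invariants in every representation of $\mathcal G/G^\circ$. By Chevalley's theorem and Lemma 2.3, they are equal. This proves Theorem A. ∎

*Proof of the Corollary.* Take $K=R(h,f)_!\,g^*\mathcal L_\alpha$. By (U), these complexes are adapted to one stratification, independent of $\alpha$ and $\ell$. By the projection formula, their realizations are the sheaves (1) and the stated connections. Their ranks are bounded independently of $p,\psi,\chi$ by [K4]. Apply Theorem A. ∎

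## 7. Proof of Theorem B

We recall the following from [FFK, Ch. 3]. A set of characters is *generic* if its complement has $O(|k'|^{\dim\mathbb G-1})$ elements over each finite extension $k'$.

- For a perverse sheaf $P$, the number $\chi_c(P\otimes\mathcal L_\chi)$ is constant for generic $\chi$. The sheaf $P$ is *negligible* if this constant is zero.
- Modulo negligible objects, $!$-convolution preserves perversity and defines a Tannakian category. Its unit is $\delta_1$ and its duality is $P^\vee=\mathrm{inv}^*\mathbb DP$.
- The groups $G_j^{\rm ari}$ and $G_j^{\rm geo}$ are the Tannakian groups of $M_j$ over the finite field and over its algebraic closure. Under our hypotheses $G_j^{\rm ari}$ is reductive and $G_j^{\rm geo}$ is normal in it.

**Matching irreducible objects.** A simple perverse Weil sheaf is the intermediate extension of an irreducible lisse Weil sheaf on a smooth subvariety. After a constant twist, that lisse sheaf has determinant of finite order. It then has an irreducible companion, that is, a sheaf for the other prime with the same trace functions [Laf, D2, Dr1].

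Intermediate extension and duality preserve equality of trace functions, by Gabber's theorem [Fu]. We obtain a bijection between the simple perverse Weil sheaves for $\ell_1$ and those for $\ell_2$. It preserves trace functions and supports. It also preserves negligibility, since $\chi_c(P\otimes\mathcal L_\chi)$ is determined by the $L$-function.

Trace functions of distinct simple objects are linearly independent [L2, 1.1.2]. Corresponding convolution products of $M_j$ and $M_j^\vee$ have the same trace functions, so their non-negligible constituents correspond. These constituents are exactly the irreducible representations of $G_j^{\rm ari}$. We get an additive bijection
$$\varphi:K^+(G_1^{\rm ari})\to K^+(G_2^{\rm ari}).$$
It is multiplicative, because convolution of sheaves induces convolution of trace functions.

**Exterior powers.** The $r$-th exterior power of $P$ is represented by the sign-isotypic summand of $P^{*r}$. Its trace function over $k'$ is
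$$\frac1{r!}\sum_{\sigma\in S_r}\operatorname{sgn}(\sigma)\,t_\sigma,$$
where $t_\sigma$ is the trace of $\sigma\circ\mathrm{Frob}$ on the stalks of $P^{*r}$.

Apply the trace formula to the form of $\mathbb G^r$ twisted by $\sigma$. It shows that $t_\sigma$ is a convolution with one factor for each cycle of $\sigma$. For a cycle of length $c$, the factor is the push-forward of the trace function of $P$ along the norm $\mathbb G(k'_c)\to\mathbb G(k')$, where $[k'_c:k']=c$. So $t_\sigma$ depends only on the trace functions of $P$, and $\varphi$ commutes with exterior powers.

**Reconstruction.** Proposition 2.2 gives an isomorphism $(G_1^{\rm ari})^\circ\simeq(G_2^{\rm ari})^\circ$ that matches each $W$ with $\varphi(W)$. In particular it matches $V_1$ with $V_2$.

The normal subgroup $G_j^{\rm geo}$ is the common kernel of the irreducible representations on which it is trivial. These are the ones given by simple perverse sheaves supported at the identity of $\mathbb G$, and $\varphi$ preserves this class. So the isomorphism matches the subgroups $G_j^{\rm geo}\cap(G_j^{\rm ari})^\circ$, and hence their identity components. ∎
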